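\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}

\title{The growth rate of sequential topological complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the asymptotic cost per stop, $\lim_s\TC_s(X)/s$, of sequential motion planning in an arbitrary finite complex $X$. It is the supremum of a family of invariants that are additive on products and are defined by complex cobordism with coefficients in valuation rings. The conjecture of Farber and Oprea predicts that this limit is an integer. We show instead that a real number $\geq4$ occurs as such a limit if and only if it is right-computable, and that irrational values occur even for simply connected complexes.
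\end{abstract}
\maketitle
\tableofcontents

\section{Statement of results}
A particle in $\mathbb{R}^m$ has to visit $s$ prescribed positions in order, while avoiding a stationary polyhedral obstacle. We ask how the complexity of planning its motion grows with $s$. The region available to the particle can have the homotopy type of any finite complex (take the interior of a regular neighborhood), so we work with an arbitrary finite connected complex $X$.

\medskip
The complexity is measured by Rudyak's invariant $\TC_s(X)$, the reduced sectional category of the fibration $X^{[0,1]}\to X^s$ that evaluates a path at $s$ equally spaced times~\cite{Ru}. It is related to the reduced Lusternik--Schnirelmann category by $\cat(X^{s-1})\leq\TC_s(X)\leq\cat(X^s)$, see~\cite{BGRT}. Since $\cat(X^s)$ is subadditive in $s$, the following limit exists.

\begin{definition}
The \emph{growth rate} of $X$ is
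$$\rho(X)=\lim_{s\to\infty}\frac{\TC_s(X)}{s}=\inf_{s\geq1}\frac{\cat(X^s)}{s}.$$
\end{definition}

Gonz\'alez and Grant~\cite{GG} computed $\TC_s$ for $n$ non-colliding particles among finitely many point obstacles. In that case the growth rate is $n$, or $n-1$ if there are no obstacles, and it is detected by cup products over a field. Our first result identifies cohomology theories that detect the growth rate of every $X$.

Let $\MUP$ be the periodic complex cobordism spectrum, and let $R=\MUP[t]=\MUP\wedge\mathbb{N}_+$. This is an $E_\infty$-ring with even homotopy, and $R_0=\pi_0R$ is the polynomial ring over $\Z$ on $t$ and the generators of the Lazard ring.

\begin{definition}
A \emph{valuation theory} is an associative ($E_1$) $R$-algebra $K$ with even homotopy such that $V=\pi_0K$ is a commutative valuation domain, $t$ is a nonzero nonunit of $V$, and $V[1/t]$ is a field. We put $v(a)=\inf\{k/s: a^s\mbox{ divides }t^k\}$ for $a\in V$. Thus $v(ab)=v(a)+v(b)$, $v(t)=1$, and $a$ divides $b$ whenever $v(a)<v(b)$.
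\end{definition}

The Ganea fibrations of $X$ determine a $V$-submodule of the vector space $K^0(X)[1/t]$. We let $\Upsilon_K(X)$ be the infimum of $v(a)$ over the constants $a$ lying in this submodule. Section~\ref{s-ganea} gives the details, and also defines the cobordism version $\cat_{\MU}$ of the category.

\begin{theorem}\label{formula}
For every finite connected complex $X$,
$$\rho(X)=\lim_{s\to\infty}\frac{\cat_{\MU}(X^s)}{s}=\sup_K\Upsilon_K(X),$$
where $K$ runs over the valuation theories. Each $\Upsilon_K$ is additive on cartesian products and takes the value $1$ on spheres. In particular, $\rho(X\times S^q)=\rho(X)+1$ for all $q\geq1$.
\end{theorem}

The formula allows us to find out which growth rates occur. A real number is \emph{right-computable} if it is the infimum of a computable sequence of rational numbers. All algebraic numbers are right-computable, and so are $\pi$, $e$, and some non-computable numbers.

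\begin{theorem}\label{values}\mbox{}
\begin{enumerate}[(i)]
\item A real number $\geq4$ is the growth rate of a finite connected complex if and only if it is right-computable.
\item Every rational number $\geq1$ is the growth rate of a simply connected finite complex, and so is the irrational number $(45-\sqrt5)/14$.
\end{enumerate}
\end{theorem}

We do not know whether the bound $4$ in (i) can be lowered to $1$.

\medskip
Farber and Oprea~\cite{FO} conjectured that $\TC_s(X)$ is eventually an arithmetic progression with difference $\cat(X)$. Farber, Kishimoto and Stanley~\cite{FKS} showed that the difference can be smaller, and proposed keeping the rest of the conjecture; see~\cite{GJ,HL,KY} for positive results. Either form predicts that $\rho(X)$ is an integer. Theorem~\ref{formula} is an integral, asymptotic counterpart of the theorems of Hess~\cite{He} and F\'elix--Halperin--Lemaire~\cite{FHL}, by which rational category is a module invariant and is additive. Its last assertion says that Ganea's conjecture, disproved by Iwase~\cite{Iw}, holds asymptotically.

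Fiberwise linearizations of the Ganea fibrations go back to~\cite{SST}. The definition of $\Upsilon_K$ is modeled on the valuative criterion for integral dependence and on the knot invariant $\Upsilon$ of~\cite{OSS}. Theorem~\ref{values}(i) parallels the description of entropies of shifts of finite type by Hochman and Meyerovitch~\cite{HM}. The idea of encoding computations in loop space homology is Anick's~\cite{Ani}.

\section{The Ganea filtration and the invariants $\Upsilon_K$}\label{s-ganea}
Write a pointed connected complex as $X\simeq B\Gamma$, with $\Gamma$ the realization of its Kan loop group. We identify Borel $\Gamma$-objects (spaces, spectra or $R$-modules) with local systems over $X$. Given a map $Z\to X$, let $\Sec(Z;-)$ denote sections of the pull-back to $Z$. On systems of $R$-modules over finite complexes, $\Sec$ commutes with colimits and turns external tensor products $\boxtimes$ into tensor products. Unadorned tensor products of modules are over $R$.

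View $E\Gamma$, the realization of $[k]\mapsto\Gamma^{k+1}$, as the space of step functions $[0,1)\to\Gamma$. Let $E_k\Gamma$ consist of the functions with at most $k$ jumps. It is a subcomplex containing the $k$-skeleton of the contractible complex $E\Gamma$, and is naturally homotopy equivalent to $\Sigma^k\Gamma^{\wedge(k+1)}$. The associated bundle is the Ganea fibration $G_k(X)\to X$, which has a section if and only if $\cat(X)\leq k$; see~\cite{CLOT}. Products of filtered spaces are filtered by $(F\times F')_k=\bigcup_{i+j=k}F_i\times F'_j$. We use two operations on step functions.
\begin{enumerate}[(a)]
\item Pairing gives a filtered equivariant map $E\Gamma\times E\Gamma'\to E(\Gamma\times\Gamma')$. There is also one in the opposite direction: restrict the two components to the two halves of the interval, and rescale.
\item Splicing two functions at a moving point gives equivariant homotopies between the two projections $E_k\Gamma\times E_l\Gamma\to E_{k+l+1}\Gamma$, compatibly in $k$. In particular, $E_k\Gamma\to E_{k+1}\Gamma$ is non-equivariantly null.
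\end{enumerate}

For a space $U$, let $C(U)$ be the cofiber of $\Sigma^\infty U_+\to\Sph$. A sequence $F=(F_0\to F_1\to\cdots)$ of $\Gamma$-spaces gives a cofiber sequence of local systems of $R$-modules
$$\cR(F)=\bigoplus_k\MUP\wedge (F_k)_+\longrightarrow R\stackrel{e}{\longrightarrow}\cC(F)=\bigoplus_k\MUP\wedge C(F_k),$$
where $t$ acts through the maps $F_k\to F_{k+1}$. This is the Rees construction, and $\cR(F\times F')\simeq\cR(F)\boxtimes\cR(F')$ for filtrations by subcomplexes. For $F=E\Gamma$ we write $\cR_X$, $\cC_X$ and $e_X$.

Let $\cat_{\MU}(X)$ be the least $k$ with $t^ke_X=0$. Equivalently, it is the least $k$ for which $\MUP\wedge (E_k\Gamma)_+\to\MUP$ has a section over $X$. Clearly $\cat_{\MU}(X)\leq\cat(X)$. Put $c=\cat(X)+1$. By (b), the inclusions $E_k\Gamma\to E_{k+c}\Gamma$ factor compatibly through a section. Hence
\begin{equation}\label{torsion}
t^c\mbox{ is null on }\cC_X,\mbox{ and on }\cC(F)\mbox{ for each shifted filtration }F_i=E_{k+i}\Gamma.
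\end{equation}

\begin{definition}\label{upsilon}
Let $K$ be a valuation theory and $f\colon Z\to X$ a map of connected complexes, with $Z$ finite. Let $L_K(f)$ be the image of
$$\pi_0\left(\Sec(Z;\cR_X)\otimes K\right)\longrightarrow K^0(Z)\longrightarrow K^0(Z)[1/t].$$
Put $\Upsilon_K(f)=\inf\{v(a):a\in V,\ a\cdot1\in L_K(f)\}$, and $\Upsilon_K(X)=\Upsilon_K(\mathrm{id}_X)$ for finite $X$.
\end{definition}

These numbers are finite, since $f$ lifts to some $G_k(X)$. By naturality, composing $f$ with a map on either side cannot increase $\Upsilon_K(f)$. Also $\Upsilon_K(X)\leq\cat_{\MU}(X)$.

\begin{proposition}\label{additive}
$\Upsilon_K(f\times f')=\Upsilon_K(f)+\Upsilon_K(f')$. Consequently $\Upsilon_K(X)\leq\rho(X)$.
\end{proposition}
\begin{proof}
Consider the right $K$-module $M=\Sec(Z;\cR_X)\otimes K$ and the left $K$-module $M'=K\otimes\Sec(Z';\cR_{X'})$. By (a), $L_K(f\times f')$ is the image of $\pi_0(M\otimes_KM')$. External products give the inequality $\leq$.

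The ring $V$ is coherent, and its finitely presented modules are sums of cyclic ones. So a perfect $K$-module is a finite sum of shifts of $K$ and of modules $K/a$ with $a\neq0$. The latter vanish when $t$ is inverted. Writing $M$ and $M'$ as filtered colimits of perfect modules, we see that $\pi_*(M\otimes_KM')$ is generated by external products and $t$-power torsion.

Now suppose $b\cdot1\in L_K(f\times f')$. Apply the K\"unneth isomorphism for $K[1/t]$ and project to the product of the even parts. We get $b(1\otimes1)\in L\otimes_VL'$ for finitely generated submodules $L\subset L_K(f)$ and $L'\subset L_K(f')$, which we may take to contain nonzero constants. These modules are free, and their constants form direct summands of rank one. The generators $a,a'$ of these summands lie in $V$, as one sees by restricting to a point. So $aa'$ divides $b$, which proves the inequality $\geq$. Finally, $s\Upsilon_K(X)=\Upsilon_K(X^s)\leq\cat(X^s)$.
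\end{proof}

For an element $z$ of a right $V/t$-module, put $\ord(z)=\inf\{v(a):za=0\}\in[0,1]$. Then
\begin{equation}\label{ordrule}
\ord(zb)=\max\{0,\ord(z)-v(b)\}.
\end{equation}
For a pointed map $w\colon S^q\to\Phi$, let $\ord_K(w)$ be $\ord$ of its class in $\pi_q(\Phi\wedge K/t)$.

\begin{lemma}\label{sphere}
Let $Y\to B$ be a fibration of connected spaces with a section and with connected fiber $\Phi$, and let $w\colon S^q\to\Phi$ with $q\geq1$. Then $\Upsilon_K(S^q\to\Phi\to Y)\geq\ord_K(w)$. In particular $\Upsilon_K(S^q)=1$.
\end{lemma}
\begin{proof}
Let $F_0$ be the local system of homotopy fibers of the section $B\to Y$, and let $F_k$ be a point for $k\geq1$. Taking the base point in $B$, we get a map from the Ganea filtration of $Y$ to $F$. We have $\cC(F)=C(F_0)\wedge R/t$. Over $\Phi$, the system $F_0$ is the path fibration, so the homotopy colimit of $C(F_0)$ over $\Phi$ is $\Sigma^\infty\Phi$. The resulting map to the constant system $\Phi\wedge R/t$ carries $e$ to the class of the projection $\Phi_+\to\Phi$. As $K^0(S^q)$ is torsion-free, every $a$ allowed in Definition~\ref{upsilon} annihilates $e$ over $S^q$, and hence annihilates the class of $w$. For the last assertion, take $B$ a point and $w$ the identity.
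\end{proof}

The next observation will be used twice. What matters is that the exponent does not depend on $N$.

\begin{lemma}\label{split}
Let $T\to R$ be a map of local systems of $R$-modules over $X$, with $t^c$ null on its cofiber. Let $M$ be an $R$-module for which $T\otimes M\to M$ has a section. Then $t^c$ is null on the cofiber of $T^{\boxtimes N}\otimes M\to M$ for every $N$.
\end{lemma}
\begin{proof}
Removing the factors $T$ one at a time writes this map as a composite of $N$ split epimorphisms. Its fiber is the direct sum of their fibers, and each of these has a pull-back of the fiber of $T\to R$ as a tensor factor.
\end{proof}

\section{Cobordism obstructions for multisectioning cartesian powers}
Here we show that the obstructions invisible to complex cobordism, stable or unstable, do not affect the growth rate.

\begin{theorem}\label{cobordism}
For every finite connected complex $X$, $\rho(X)\leq\cat_{\MU}(X)$.
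\end{theorem}

We need two known results. The first is the quantitative form, due to Hopkins and Smith, of the nilpotence theorem~\cite{DHS}; see~\cite[Section~3]{Ma} and~\cite[Appendix~B]{BHS}. Let $I\to\Sph$ be the fiber of the unit of $\MU$. There is a function $\varphi(n)=o(n)$ such that
\begin{equation}\label{HS}
I^{\wedge\varphi(n)}\wedge\tau_{\leq n}\Sph\longrightarrow\tau_{\leq n}\Sph\quad\mbox{is null.}
\end{equation}
(The $p$-local statements imply the integral one: $\tau_{[1,n]}\Sph$ is the sum of its localizations, and at $p$ the exponent needed is at most $1+n/(2p-3)$ by connectivity.) Suppose a map $C\to C'$ of local systems of spectra is a composite of $\varphi(n)$ maps, each null after smashing with $\MU$. Then it lifts to $I^{\wedge\varphi(n)}\wedge C'$, so $C\to C'\to\tau_{\leq n}\Sph\wedge C'$ is null.

The second is the Goodwillie tower $\{P_j\}$ of the identity functor of unpointed spaces; see~\cite{Go,Jo} and~\cite[Theorem~6.1.2.4 and Proposition~6.1.2.11]{Lu}. The space $P_0U$ is a point, and there are natural fiber sequences
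\begin{equation}\label{tower}
P_jU\to P_{j-1}U\to\Omega^\infty\Sigma D_j(C(U)),\qquad D_j(C)=\left(\partial_j\wedge(\Sigma^{-1}C)^{\wedge j}\right)_{h\Sigma_j},
\end{equation}
where $\partial_j$ is non-equivariantly a wedge of $(1-j)$-spheres. If $U$ is $h$-connected with $h\geq1$, then $U\to P_jU$ is $((j+1)h+1)$-connected.

\begin{proof}[Proof of Theorem~\ref{cobordism}]
Put $k=\cat_{\MU}(X)$, $c=\cat(X)+1$ and $d=\dim X$. Discard the first $k$ stages of the Ganea filtration by setting $F_i=E_{k+i}\Gamma$. Then $\cR(F)\to R$ has a section. Fix $N$, and let $U_i=(F^N)_i$, a local system of spaces over $X^N$. By~\eqref{torsion} and Lemma~\ref{split}, each map $C(U_i)\to C(U_{i+c})$ is null after smashing with $\MUP$, and hence with $\MU$. With $n=dN$, it follows from~\eqref{HS} that
\begin{equation}\label{null}
C(U_i)\longrightarrow\tau_{\leq n}\Sph\wedge C(U_{i+c\varphi(n)})\quad\mbox{is null over }X^N.
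\end{equation}
Moreover $U_i$ is $(i-1)$-connected, because it contains the $i$-skeleton of $(E\Gamma)^N$.

Given $\varepsilon>0$, put $r=\lceil d/\varepsilon\rceil$ and $i_j=\lceil\varepsilon N\rceil+1+jc\varphi(n)$. We claim that $P_jU_{i_j}$ has a section over $X^N$. This is clear for $j=0$. By~\eqref{tower}, the obstruction to lifting a section of $P_{j-1}U_{i_{j-1}}$ lies in $\pi_0\Sec(X^N;\Sigma D_jC(U_{i_{j-1}}))$. Push the section forward to $P_{j-1}U_{i_j}$, and write $C=C(U_{i_j})$. By~\eqref{null}, the new obstruction is killed by
$$\Sigma D_j(C)\longrightarrow\Sigma D_j(\tau_{\leq n}\Sph\wedge C).$$
Since $C$ is $2$-connected, the fiber of this map is $n$-connected. As $\dim X^N=n$, the map is injective on $\pi_0\Sec(X^N;-)$. So the obstruction vanishes, proving the claim.

The map $U_{i_r}\to P_rU_{i_r}$ is $n$-connected, so $U_{i_r}$ has a section too. By (a), it maps to $E_{kN+i_r}(\Gamma^N)$. Therefore
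$$\cat(X^N)\leq kN+\lceil\varepsilon N\rceil+1+rc\varphi(dN).$$
The numbers $r$ and $c$ do not depend on $N$, and so $\rho(X)\leq k+\varepsilon$.
\end{proof}

\section{Valuation rings and proof of Theorem~\ref{formula}}
It remains to pass from valuation theories back to cobordism. Call an $R_0$-algebra $V$ a \emph{test ring} if it is a countable valuation domain with algebraically closed fraction field. We first realize test rings by ring spectra. For a finite list $x$ of variables, $R[x]$ denotes the corresponding polynomial $E_\infty$-ring.

\begin{lemma}\label{realize}
For each test ring $V$ there is a sequence $R=K_0\to K_1\to\cdots$ of associative $R$-algebras with even homotopy, whose colimit $K_V$ has $\pi_0K_V=V$. Each $K_i$ is of the form $R[x]/f_1\otimes_{R[x]}\cdots\otimes_{R[x]}R[x]/f_r$ for a regular sequence $f_1,\ldots,f_r$ in some $R_0[x]$.
\end{lemma}
\begin{proof}
Every finitely generated subring $B'\subset V$ lies in a regular one (cf.~\cite{AD}). Indeed, by de Jong~\cite[Theorems~4.1 and~8.2]{dJ} there is a proper, surjective, generically finite map from a regular integral scheme to $\operatorname{Spec}B'$. The function field of this scheme embeds in the fraction field of $V$. By the valuative criterion $\operatorname{Spec}V$ lifts to the scheme, and it lands in an affine open set.

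Write $R_0=\Z[z_1,z_2,\ldots]$, enumerate $V$, and put $B_0=\Z$. Given $B_{i-1}$, choose a regular finitely generated subring $B_i\subset V$ containing the images of $B_{i-1}$ and $z_i$, and the $i$-th element of $V$. Present $B_i$ as a quotient of a polynomial ring $B_{i-1}[z_i,x]$. Both rings are regular, so the kernel is locally generated by a regular sequence. After inverting an element $h$ that is a unit in $V$, it is globally so generated. The inversion itself adds one variable $x'$ and the regular relation $hx'-1$. Thus each $A_i=B_i[z_{i+1},z_{i+2},\ldots]$ is the quotient of a polynomial ring over $A_{i-1}$ by a regular sequence. We have $A_0=R_0$ and $\operatorname{colim}A_i=V$.

If $S$ is an $E_\infty$-ring with even homotopy and $f\in\pi_0S$ is not a zero divisor, then $S/f$ is an associative $S$-algebra~\cite[Section~3]{Ang}. So we obtain $K_i$ from $K_{i-1}$ by adjoining the new variables and tensoring with one such quotient for each new relation. By regularity, $K_i$ has even homotopy and $\pi_0K_i=A_i$.
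\end{proof}

The next lemma is a topological version of the descendability of $h$-covers, due to Bhatt and Scholze~\cite[Section~11]{BS}.

\begin{lemma}\label{descent}
For each test ring $V$, choose one term $K'_V$ of its sequence in Lemma~\ref{realize}. Then $R$ lies in the thick subcategory $\cI$ of $R$-modules generated by all modules over the algebras $K'_V$.
\end{lemma}
\begin{proof}
Let $J\subset R_0[x]$ be a finitely generated ideal. Call an $R[x]$-module \emph{$J$-nilpotent} if each element of $J$ acts on it by a nilpotent endomorphism. Call the presentation $A=R_0[x]/J$ \emph{good} if all $J$-nilpotent modules lie in $\cI$.

Recall that $f^2$ is null on $M/f$. Conversely, if $f^k$ is null on $M$, then $M$ is a retract of $M/f^k$, and so lies in the thick subcategory generated by $M/f$. It follows that each $\pi_0K'_V$ is good, with the presentation of Lemma~\ref{realize}. The zero ring is also good. We record four further properties, in which $M$ is any $J$-nilpotent module and elements of $A$ are lifted to $R_0[x]$.
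\begin{enumerate}[(1)]
\item \emph{If $A$ receives an $R_0$-algebra map from a good $R_0[x']/J'$, it is good.} Let the map send $x'_i$ to $g_i(x)$. The iterated cofiber $M[x']/(x'_i-g_i)_i$ is $J'$-nilpotent, and is equivalent to $M$ as an $R$-module. In particular, goodness does not depend on the presentation.
\item \emph{If $ab=0$ in $A$, and $A/a$ and $A/b$ are good, so is $A$.} Indeed, $M$ lies in the thick subcategory generated by $M/ab$, which is an extension of $M/a$ and $M/b$.
\item \emph{If $A[z]/g$ is good for a monic $g$ of positive degree, so is $A$.} Indeed, $M[z]/g$ is a sum of copies of $M$.
\item \emph{If $A[z]/(az-b)$ and $A[z]/(a-bz)$ are good, so is $A$.} Multiplication by $az-b$ gives a map of diagrams
$$\left(M[z]\to M[z^{\pm1}]\leftarrow z^{-1}M[z^{-1}]\right)\longrightarrow\left(M[z]\to M[z^{\pm1}]\leftarrow M[z^{-1}]\right).$$
Their pull-backs are $0$ and $M$. So $M$ is the pull-back of the three cofibers, and these lie in $\cI$.
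\end{enumerate}
Suppose $R_0$ is not good. By (2)--(4), an algebra that is not good maps to another such algebra in which any one of the following tasks is accomplished: one factor of a given zero product vanishes; a given monic polynomial has a root; one of two given elements divides the other. All these algebras are countable. So there is a chain $R_0\to A^{(1)}\to A^{(2)}\to\cdots$ of algebras that are not good, in which every task arising at any stage is eventually accomplished. Its colimit $V$ is a test ring. The good algebra $\pi_0K'_V$ is finitely presented, so its map to $V$ factors through some $A^{(i)}$. This contradicts (1). Hence $R_0$ is good, and $R\in\cI$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
Theorem~\ref{cobordism} gives $s\rho(X)=\rho(X^s)\leq\cat_{\MU}(X^s)\leq\cat(X^s)$, and hence the first equality. In view of Proposition~\ref{additive} and Lemma~\ref{sphere}, it is enough to prove $\rho(X)\leq\lambda$ for each $\lambda>\sup_K\Upsilon_K(X)$.

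We claim that for each test ring $V$ there is an $s$ with
\begin{equation}\label{vanish}
t^{\lfloor\lambda s\rfloor}e_{X^s}=0\quad\mbox{in}\quad\pi_0\left(\Sec(X^s;\cC_{X^s})\otimes K_V\right).
\end{equation}
This is clear if $t=0$ in $V$, and follows from~\eqref{torsion} if $t$ is a unit. Otherwise the $t$-completion $K$ of $K_V$ is a valuation theory, and by~\eqref{torsion} we may replace $K_V$ by $K$ in~\eqref{vanish}. Since $\Upsilon_K(X)<\lambda$, some class $a+\nu\in K^0(X)$ lifts to $\Sec(X;\cR_X)\otimes K$, where $a$ is a constant with $v(a)<\lambda$, and $t^b\nu=0$ for some $b$. Take its $s$-th external power and multiply by $t^b$. This shows that the constant $t^ba^s$ lifts to $\Sec(X^s;\cR_{X^s})\otimes K$. For large $s$ this constant divides $t^{\lfloor\lambda s\rfloor}$, which proves the claim.

The vanishing~\eqref{vanish} already holds over some term $K'_V$ of the sequence defining $K_V$. By Lemma~\ref{descent}, $R$ lies in the thick subcategory generated by finitely many modules $M_1,\ldots,M_r$, each over some $K'_V$. By external products, the vanishing persists when $s$ is replaced by a multiple. So we may use one value of $s$ for these finitely many algebras.

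Put $k=\lfloor\lambda s\rfloor$, and let $T\to R$ be the fiber of $t^ke_{X^s}\colon R\to\cC_{X^s}$. Each $T\otimes M_i\to M_i$ has a section. Let $C_N$ be the cofiber of $T^{\boxtimes N}\to R$. The modules $M$ for which a single power of $t$ is null on $C_N\otimes M$ for all $N$ form a thick subcategory. It contains the $M_i$ by~\eqref{torsion} and Lemma~\ref{split}, so it contains $R$. Thus, for some $c'$ independent of $N$, the map $t^{c'}\colon R\to R$ lifts to $T^{\boxtimes N}$.

By construction there is a map $T\to\cR_{X^s}$ covering $t^k\colon R\to R$. Hence $t^{kN+c'}$ lifts to $\cR_{X^{sN}}$. Theorem~\ref{cobordism} now gives
$$sN\rho(X)=\rho(X^{sN})\leq\cat_{\MU}(X^{sN})\leq kN+c'.$$
Letting $N\to\infty$, we get $\rho(X)\leq k/s\leq\lambda$.
\end{proof}

\section{Prescribed growth rates}
This section proves Theorem~\ref{values}. We first turn the function $K\mapsto\ord_K(w)$ of a homotopy class into a growth rate. We then construct classes for which this function is controlled by a computation. Recall that $G_1(Y)\simeq\Sigma\Omega Y$, so that a pointed map from a suspension to $Y$ has a canonical lift to $G_1(Y)$.

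\begin{proposition}\label{attach}
Let $Y$ be a finite connected complex which, up to homotopy, fibers over a space $B$ with a section and with fiber $\Sigma W$. Let $w\colon S^{q-1}\to W$ be a pointed map, with $q\geq4$ even, and let $N\geq1$. Suppose that $G_N(Y)\to Y$ has a section whose restriction along $\Sigma w\colon S^q\to\Sigma W\to Y$ is homotopic to the canonical lift. Then the finite complex
$$X=Y\cup_{S^q\times\{*\}}\left(S^q\times(S^3)^N\right)$$
has $\Upsilon_K(X)=N+\ord_K(w)$ for all $K$. Hence $\rho(X)=N+\sup_K\ord_K(w)$.
\end{proposition}
\begin{proof}
Put $Z=S^q\times(S^3)^N$. The map $\Sigma w\times\mathrm{id}\colon Z\to Y\times(S^3)^N$ factors through $X$. So Proposition~\ref{additive} and Lemma~\ref{sphere} give $\Upsilon_K(X)\geq N+\ord_K(w)$.

For the other inequality, pair the canonical sections over the $N+1$ spheres as in (a). This gives a section of $G_N(Z)$ over the complement of the top cell, whose dimension is $D=q+3N$. By hypothesis, its image in $G_N(X)$ extends over $Y$. Let $\Gamma$ be the loop group of $X$. Then $t^Ne_X$ comes from an obstruction class on the top cell,
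$$h\in\pi_DC(E_N\Gamma)=\pi_D\left(\Sigma^\infty\Sigma^{N+1}(\Omega X)^{\wedge(N+1)}\right),$$
and $h$ is the image of a class $h_0\in\pi_D(\Sigma^\infty\Sigma^{N+1}(\Omega Z)^{\wedge(N+1)})$.

The spectrum $\Sigma^\infty(\Omega Z)_+$ is a wedge of spheres, given by the monomials in the bottom cell $\omega$ of $\Omega S^q$ and the bottom cells of the factors $\Omega S^3$. Positive stems map to zero in $\MU_*$. So, in $\MU$-homology, $h_0$ is an integer combination of smash products of such monomials, of total degree $D-N-1$. This degree is odd, so every term involves $\omega$. The image of each term in $C(E_N\Gamma)$ therefore factors through a suspension of $w$. It follows that any $a\in V$ annihilating $w$ in $\pi_*(W\wedge K/t)$ annihilates $h$ in $\pi_*(C(E_N\Gamma)\wedge K/t)$.

By (b), the non-equivariant $R$-linear map $C(E_N\Gamma)\wedge R\to\cC_X$ factors through $C(E_N\Gamma)\wedge R/t$. So $a$ annihilates the image of $h$ in $\pi_D(\cC_X\otimes K)$, and hence annihilates $t^Ne_X$. Thus $\Upsilon_K(X)\leq N+v(a)$.
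\end{proof}

A \emph{machine} has $\ell\geq1$ stacks, each with a finite alphabet, a finite set of states including an initial state $c_0$, and a finite set of rules. Let $A$ be the tensor product over $\Z$ of the free associative rings on the $\ell$ alphabets. A \emph{configuration} is a formal product $m\sigma$ of a monomial $m\in A$ and a state $\sigma$; the letters nearest to $\sigma$ are the tops of the stacks. A \emph{rule} is a pair of configurations $c\to c'$ together with a \emph{type} $(i,j)\in\mathbb{N}^2$, where $ij=0$. For each monomial $m$ it gives a \emph{move} $mc\to mc'$ of the same type. Letters and states carry weights in $\mathbb{N}$, extended additively, and each rule must satisfy $\wt(c')=\wt(c)+i$.

Let $\theta>0$ be real and $\kappa\geq1$ an integer. The machine has \emph{slope} $\theta$ and \emph{tolerance} $\kappa$ if the following hold.
\begin{enumerate}[(M1)]
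\item No move ends at $c_0$, and exactly one move ends at each other configuration reachable from $c_0$. Thus the reachable configurations form a tree, which is a whole component of the graph of moves. Let $(i(c),j(c))$ be the sum of the types along the path from $c_0$ to $c$.
\item $j(c)\leq\theta\, i(c)$ for all reachable $c$.
\item For each $\theta'\in[0,\theta)$ there is an infinite path from $c_0$ along which $j-\theta'i$ is at least $-\kappa$ and is unbounded above.
\end{enumerate}

\begin{proposition}\label{machine}
Given such a machine and integers $n>\kappa+\theta$ and $N\geq\ell+1$, there is a finite connected complex $X$ with
$$\rho(X)=N+1-\frac{\kappa+\theta}{n}.$$
It is simply connected if all letters have positive weight.
\end{proposition}
\begin{proof}
\emph{Construction.} Fix an odd prime $p$, and let $P$ be a mod $p^n$ Moore space whose bottom cell has large odd dimension. By Adams~\cite[Theorem~1.7]{Ad}, there is a map $\Sigma^dP\to P$, with $d>0$ even, that is an isomorphism in complex $K$-theory. In $\MU$-homology it is multiplication by some $y\in\MU_d$, and $y$ is not divisible by $p$. We denote the map by $y$ as well.

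For each stack take a wedge of spheres, with one $S^{d\wt(a)+1}$ for each letter $a$. Let $B$ be the product of these $\ell$ wedges, and $\Gamma$ its loop group. A letter of positive weight gives a class in $\pi_*(\Sigma^\infty\Gamma_+)$, the bottom cell of the looped sphere. A letter of weight zero gives a loop $g\in\pi_0\Gamma$, and to this letter we assign the class $g+g^{-1}$. Put $W_0=\bigvee_\sigma\Sigma^{d\wt(\sigma)}P$, the wedge over the states. Multiplying the classes of the letters, each configuration $c$ gives a stable map $\Sigma^{d\wt(c)}P\to\Gamma_+\wedge W_0$. So a rule of type $(i,j)$ gives a stable map
$$y^ic-p^jc'\colon\Sigma^{d\wt(c')}P\longrightarrow\Gamma_+\wedge W_0.$$
Let $w\colon S^{q-1}\to W_0$ be the restriction of $p^\kappa yc_0$ to the bottom cell; here $q$ is even. If $P$ is highly enough connected, these finitely many stable maps are maps of spaces. Let $W$ be the pointed $\Gamma$-space obtained from $\Gamma_+\wedge W_0$ by attaching a free $\Gamma$-cone along $y^ic-p^jc'$ for each rule.

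The space $Y=\Sigma W\times_\Gamma E\Gamma$ fibers over $B$ with a section. Up to homotopy, it is obtained from $B\vee\Sigma W_0$ by attaching the cone on a finite complex. As $\cat(B)\leq\ell$, the canonical lift over $\Sigma W_0$ extends to a section of $G_\ell(Y)$ over $B\vee\Sigma W_0$. By (b), it then extends to a section of $G_{\ell+1}(Y)$ over $Y$. So Proposition~\ref{attach} applies, and it remains to show that $\sup_K\ord_K(w)=1-(\kappa+\theta)/n$, with $w$ regarded as a map to $W$.

\smallskip
\emph{Reduction to algebra.} Fix $K$ and put $O=V/(t,p^n)$. This is the homotopy of $P\wedge K/t$ in odd degrees, which we identify by periodicity. Let $Q$ be the $O$-module generated by all configurations, subject to the relation $y^ic=p^jc'$ for each move. It is also an $A$-module.

The spectrum $\Sigma^\infty\Gamma_+$ is a wedge of even spheres. Its homology ring $H$ is the tensor product, over the stacks, of free products of rings $\Z[g^{\pm1}]$ and $\Z[a]$, one for each letter. The cofiber sequence defining $W$ therefore embeds $H\otimes_AQ$ in $\pi_{q-1}(W\wedge K/t)$.

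The map $Q\to H\otimes_AQ$ is injective. To see this, make $Q\otimes_\Z(\Z^2)^{\otimes\ell}$ into an $H$-module as follows. Letters of positive weight act on $Q$. The loop $g$ of a letter $a$ of weight zero acts by $\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$, using the factor $\Z^2$ of its stack. Then $g+g^{-1}$ acts as $a$, so this $H$-module restricts to a sum of copies of the $A$-module $Q$. We conclude that $\ord_K(w)=\ord(p^\kappa yc_0)$, computed in $Q$.

\smallskip
\emph{Upper bound.} Put $\alpha=v(p)$ and $\beta=v(y)$. By~\eqref{ordrule},
\begin{equation}\label{crude}
\ord_K(w)\leq\max\{0,\min\{1,n\alpha\}-\kappa\alpha-\beta\}.
\end{equation}
So we may assume $0<\alpha<\infty$. If $\beta\geq\theta\alpha$, the right-hand side is at most $1-(\kappa+\theta)/n$.

Suppose $\beta<\theta\alpha$. For a move $c\to c'$ of type $(i,j)$, the relation $y^ic=p^jc'$ and the condition $ij=0$ give $\ord(c)\leq\max\{0,\ord(c')+i\beta-j\alpha\}$. For reachable $c$, put $\delta(c)=i(c)\beta-j(c)\alpha$. The inequality becomes
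$$\ord(c)+\delta(c)\leq\max\{\delta(c),\ \ord(c')+\delta(c')\}.$$
Along the path given by (M3) for $\theta'=\beta/\alpha$, the function $\delta$ is at most $\kappa\alpha$ and is unbounded below. As $\ord\leq1$, iterating the inequality gives $\ord(c_0)\leq\kappa\alpha$. Hence $\ord_K(w)=0$.

\smallskip
\emph{Lower bound.} Give $R_0$ the Gauss valuation with $v(p)=1/n$ and $v(t)=1$, in which a Lazard generator of degree $2k$ has value $2k\theta/(nd)$. Since $y$ is homogeneous and not divisible by $p$, we have $v(y)=\theta/n$. Extend $v$ to an algebraic closure of the fraction field, and let $V$ be the valuation ring. Lemma~\ref{realize} gives a valuation theory $K=K_V$, and $O=V/t$. By (M2), $y^{i(c)}/p^{j(c)}$ lies in $V$ for each reachable $c$. By (M1), sending $c$ to this element, and unreachable configurations to zero, defines a homomorphism $Q\to V/t$. It takes $p^\kappa yc_0$ to $p^\kappa y$. Thus $\ord_K(w)\geq1-(\kappa+\theta)/n$.
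\end{proof}

\begin{proof}[Proof of Theorem~\ref{values}]
Positive integers are realized by products of $3$-spheres, so we only need to realize non-integers.

\smallskip
(i) Triangulate $X$. We have $\cat(X^s)\leq k$ if and only if some iterated barycentric subdivision of $X^s$ is a union of $k+1$ subcomplexes with null-homotopic inclusions. By simplicial approximation this condition has a finite certificate. So the corresponding fractions $k/s$ can be enumerated, and their infimum $\rho(X)$ is right-computable.

Conversely, let $N+r$ be right-computable, with $N\geq4$ an integer and $0<r<1$. Choose an integer $n$ with $n(1-r)>2$, and write $n(1-r)=\kappa+\theta$ with $\kappa\geq2$ an integer and $0<\theta\leq1$. Then $\theta$ is the supremum of a computable sequence of positive rationals $\theta_k$. Consider the following nondeterministic program. It chooses $k$ and computes $\theta_k$. Then, for $i=1,2,\ldots$, it makes one move of type $(1,0)$, followed by moves of type $(0,1)$ until it has made $\lfloor i\theta_k\rfloor$ of those in all. Its other moves have type $(0,0)$.

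Two stacks simulate a Turing tape, so this program is carried out by finitely many rules on two stacks. Give their letters and the states weight zero. Following Bennett~\cite{Be}, add a third stack on which each rule pushes its own name. The name of a rule of type $(i,j)$ gets weight $i$. The top of the third stack determines the last move, which gives (M1). On the run that chooses $k$ we have $-2\leq j-\theta_ki\leq0$ and $i\to\infty$, which gives (M2) and (M3). Proposition~\ref{machine} yields a complex with growth rate $N+r$.

\smallskip
(ii) Let $0<i<j$ and $N\geq1$ be integers. In Proposition~\ref{attach}, let $B$ be a point, $W$ a mod $p^j$ Moore space with bottom cell $S^3$, and $w$ the bottom cell multiplied by $p^i$. Then $\ord_K(w)=\max\{0,\min\{1,jv(p)\}-iv(p)\}$. This is largest when $v(p)=1/j$, a value realized by a Gauss valuation as above. So the growth rate is $N+1-i/j$.

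For the irrational value, use two stacks with letters $\mathtt a,\mathtt b$ and end markers $\langle$ and $\rangle$, all of weight $1$. We write the stacks on the two sides of the state, with their tops next to it. The states $c_0,\mathsf L,\mathsf R_{\mathtt a},\mathsf R_{\mathtt b}$ have weights $0,2,3,3$. For $x,x'\in\{\mathtt a,\mathtt b\}$ there are rules
$$x\,\mathsf L\to\mathsf L\,x,\qquad\langle\,\mathsf L\,x\to\langle\,\mathsf R_x,\qquad\mathsf R_x\,x'\to x'\,\mathsf R_x$$
of type $(0,0)$. The remaining rules are
$$c_0\to\langle\,\mathtt b\,\mathsf L\,\rangle,\qquad\mathsf R_{\mathtt a}\,\rangle\to\mathtt{ab}\,\mathsf L\,\rangle,\qquad\mathsf R_{\mathtt b}\,\rangle\to\mathtt a\,\mathsf L\,\rangle,$$
of types $(5,0)$, $(1,0)$ and $(0,1)$ respectively. The state and the letters next to it determine the last move, so (M1) holds.

This machine runs a queue. It repeatedly removes the first letter $x$ and appends $\psi(x)$, where $\psi(\mathtt a)=\mathtt{ab}$ and $\psi(\mathtt b)=\mathtt a$ is the Fibonacci substitution. The removed letters form the infinite word $\xi=\mathtt b\,\psi(\xi)$. Put $\theta=(\sqrt5-1)/2$. For a word $u$, let $\Delta(u)$ be the number of $\mathtt b$'s minus $\theta$ times the number of $\mathtt a$'s. Then $\Delta(\psi(u))=-\theta\Delta(u)$. Each nonempty prefix of $\xi$ is $\mathtt b\,\psi(u)$ or $\mathtt b\,\psi(u)\,\mathtt a$ for a shorter prefix $u$. By induction, $|\Delta|\leq1/(1-\theta)$ on all prefixes.

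After the first move, $j-\theta i=\Delta(u)-5\theta$ for some prefix $u$, so $-6\leq j-\theta i\leq0$. Also $i\to\infty$ along the run. The machine therefore has slope $\theta$ and tolerance $6$. Proposition~\ref{machine}, with $n=7$ and $N=3$, gives a simply connected finite complex with growth rate $4-(6+\theta)/7=(45-\sqrt5)/14$.
\end{proof}

\end{document}
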